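\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}

\numberwithin{equation}{section}
\def\nt{\noindent}
\def\R{\mathbb R}
\def\Sing{{\rm Sing}}
\def\W{\mathcal W}
\def\e{\epsilon}

\begin{document}

\title{Trivial centralizers for generic smooth flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We answer Smale's question on generic centralizers for flows in the $C^\infty$ topology. Let $M$ be a closed connected manifold. A $C^\infty$ vector field $X$ on $M$ has {\it trivial centralizer} if every $C^\infty$ vector field that commutes with $X$ is a constant multiple of $X$. We prove that this holds for a $C^\infty$ generic $X$, with or without singularities. We also prove that a $C^\infty$ generic Hamiltonian on a closed symplectic manifold has no smooth first integral independent of the energy.
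\end{abstract}

\maketitle

\section{Introduction}

A continuous symmetry lowers the order of a differential equation, and a typical equation is expected to have none. For systems of discrete time, Smale \cite{Sm} asked in his twelfth problem whether a typical $C^r$ diffeomorphism commutes only with its iterates. Kopell \cite{Ko} had settled the case of the circle, Palis-Yoccoz \cite{PY} treated $C^\infty$ Axiom A diffeomorphisms with strong transversality, and Bonatti-Crovisier-Wilkinson \cite{BCW} solved the problem for $r=1$.

For systems of continuous time the notion is the following. Let $M$ be a closed connected Riemannian manifold of dimension $d\ge 2$, and let $\mathcal X^\infty(M)$ be the space of $C^\infty$ vector fields on $M$ with the $C^\infty$ topology.

\begin{Definition}
{\rm The {\it centralizer} of $X\in\mathcal X^\infty(M)$ is the set of $Y\in\mathcal X^\infty(M)$ with $[X,Y]=0$. It is {\it trivial} if it equals $\{cX: c\in\R\}$.}
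\end{Definition}

Whether a $C^r$ generic vector field has trivial centralizer is asked by Leguil-Obata-Santiago \cite[Question 2]{LOS}. The known results are of two kinds. Those of the first kind assume some hyperbolicity or expansiveness. Kato-Morimoto \cite{KM} treated Anosov flows, Oka \cite{O} expansive flows, Sad \cite{Sa} $C^\infty$ Axiom A flows with strong transversality, and Bonomo-Rocha-Varandas \cite{BRV} Komuro expansive flows. Those of the second kind concern the $C^1$ topology, where closing and connecting lemmas are available. Bonomo-Varandas \cite{BV} treated $C^1$ generic conservative flows, and it is proved in \cite{LOS} that every vector field commuting with a $C^1$ generic $X$ is the product of $X$ and a first integral.

In this paper we answer the question for $r=\infty$, with no assumption on the dynamics.

\vskip 0.2cm
\nt {\bf Theorem A. } {\it There is a residual set $\mathcal R\subset\mathcal X^\infty(M)$ such that every $X\in\mathcal R$ has trivial centralizer.}
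\vskip 0.2cm

For Hamiltonian flows the question is the one about additional first integrals, which goes back to Poincar\'e. Markus-Meyer \cite{MM} proved that a $C^\infty$ generic Hamiltonian is not completely integrable. As far as we know, in arbitrary dimension the absence of even one additional integral has been obtained only for $C^2$ generic Hamiltonians, through the closing lemma (see \cite{R, PR, BV}). By Herman \cite{He}, that lemma is false for $C^\infty$ Hamiltonians on some closed symplectic manifolds. Our proof does not use periodic orbits, and it applies in this setting too.

\vskip 0.2cm
\nt {\bf Theorem B. } {\it Let $(M,\omega)$ be a closed symplectic manifold. There is a residual set $\mathcal H\subset C^\infty(M)$ such that, for any $H\in\mathcal H$ and any $F\in C^\infty(M)$ with $\{F,H\}=0$, one has $dF\wedge dH=0$ everywhere.}
\vskip 0.2cm

Thus $F$ is constant on every connected component of every regular energy level. We do not decide whether these properties hold on open and dense sets. Nor does Theorem A imply its analogue for $C^\infty$ diffeomorphisms, because our perturbations include changes of time.

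The starting point is the rescaled expansiveness of Wen-Wen \cite{WW}, which develops ideas of Liao and of Gan-Yang \cite{GY}. There the distance between two orbits is measured relative to the flow speed $\|X\|$. A displacement of relative size $\delta$ along an orbit is then a time shift of at most $3\delta$, however close the orbit is to a singularity \cite[Lemma 2.3]{WW}. Now if the singularities of $X$ are nondegenerate, a commuting field $Y$ satisfies $\|Y\|\le C\|X\|$. Wherever $Y$ is transverse to $X$, it is therefore an infinitesimal failure of rescaled expansiveness.

We record such failures along the orbit of a point $x$ by a subspace $Z(X,x)$ of $T_xM$, whose dimension is generically a local minimum. If $x$ is recurrent, we lower this dimension by a perturbation of the form $(X+\e Y)/\rho$, where $\rho$ is a function close to $1$. Otherwise a cohomological equation could be solved for a residual set of $\e$. Its solutions are time shifts, the rescaling makes them a compact family, and Fourier analysis shows that this is impossible. Wandering points are treated by counting jets, using a volume rescaled by the flow speed.

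\section{Extendable vectors}

We write $\varphi_t$ for the flow of $X$, $\Phi_t=d\varphi_t$ for its tangent flow, $\Sing(X)$ for its set of singularities, and $M_X=M\setminus\Sing(X)$. We call $X$ {\it nondegenerate} if its derivative at every singularity is invertible. This is an open and dense condition.

Let $X$ be nondegenerate. Denote by $\W=\W(X)$ the space of $C^1$ vector fields on $M$ that have Lipschitz derivative and vanish on $\Sing(X)$. Its closed ball $\W_K$ of radius $K$ in the $C^{1,1}$ norm is compact in the $C^1$ topology. The set $\Sing(X)$ is finite, and near a singularity $\sigma$ the speed $\|X(y)\|$ is comparable to $d(y,\sigma)$. Hence there is $C>0$ such that
\begin{equation}\label{relative}
\|V(y)\|\le C\|V\|_{C^1}\|X(y)\| \quad \text{for all } V\in\W,\ y\in M,
\end{equation}
and also
\begin{equation}\label{volume}
\int_M\|X\|^{-\beta}\,d{\rm vol}<\infty \quad \text{for all } \beta<d.
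\end{equation}

Let $Y\in\mathcal X^\infty(M)$ commute with $X$. The flow of $Y$ preserves the finite set $\Sing(X)$, so $Y\in\W$. Put
$$X_\e=X+\e Y.$$
By (\ref{relative}) there is $\e_0>0$ such that, for $|\e|\le\e_0$, the field $X_\e$ is nondegenerate and $\frac12\|X\|\le\|X_\e\|\le 2\|X\|$ pointwise. In particular $\W(X_\e)=\W$. For $V\in\W$ define the {\it time shift}
$$u_{V,\e}=\frac{\langle V,X_\e\rangle}{\|X_\e\|^2}.$$
This is a $C^1$ function on $M_X$, which need not extend continuously to the singularities. We write $C_b$ for bounded continuous functions with the supremum norm.

\begin{Lemma}\label{compact}
For any $K>0$, the set $\{u_{V,\e}: V\in\W_K,\ |\e|\le\e_0\}$ is compact in $C_b(M_X)$.
\end{Lemma}

\begin{proof}
Rescale by the flow speed, putting $V^*=V/\|X\|$ and $X_\e^*=X_\e/\|X\|$. By (\ref{relative}) these are bounded on $M_X$, and in the supremum norm they depend continuously on $V$ (in the $C^1$ topology) and on $\e$. Since $\|X_\e^*\|\ge1/2$, the same is true of $u_{V,\e}=\langle V^*,X_\e^*\rangle/\|X_\e^*\|^2$. Our set is thus a continuous image of $\W_K\times[-\e_0,\e_0]$.
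\end{proof}

\begin{Definition}
{\rm A vector $v\in T_xM$ is {\it extendable} for $X$ if there is $W\in\W(X)$ with $W(\varphi_t(x))=\Phi_t(v)$ for all $t\in\R$. The extendable vectors at $x$ form a linear space, denoted $Z(X,x)$.}
\end{Definition}

Equivalently, $W(x)=v$ and $[X,W]=0$ along the orbit of $x$. By (\ref{relative}), $\Phi_t(v)$ stays bounded relative to the flow speed. Singularities outside the closure of the orbit of $x$ are irrelevant to the definition, since $W$ can be cut off near them.

We will use the following theorem of Fort \cite{Fo}. If a map from a metric space to the nonempty compact subsets of a compact metric space has closed graph, then it is continuous for the Hausdorff distance at a residual set of points. In applying it to compact families of symmetries we follow \cite{BCW}.

\begin{Proposition}\label{generic}
$(1)$ There is a residual set $\mathcal R_1\subset\mathcal X^\infty(M)$ of nondegenerate fields such that, for any $X\in\mathcal R_1$ and any $x$ in a residual subset of $M$ depending on $X$,
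$$\dim Z(X',x)\ge\dim Z(X,x)$$
for all $X'$ close enough to $X$.

$(2)$ If $M$ is symplectic, there is a residual set $\mathcal H\subset C^\infty(M)$ of Morse functions such that, for any $H\in\mathcal H$ and any $x$ in a residual subset of $M$ depending on $H$,
$$\dim\big(Z(X_{H'},x)\cap\ker d_xH'\big)\ge\dim\big(Z(X_H,x)\cap\ker d_xH\big)$$
for all $H'$ close enough to $H$. Here $X_H$ is the Hamiltonian vector field of $H$.
\end{Proposition}

\begin{proof}
For $K\in\mathbb N$, let $Z_K(X,x)$ be the set of vectors at $x$ that are extendable by some $W\in\W_K(X)$. It contains $0$ and lies in a fixed compact subset of $TM$.

The map $(X,x)\mapsto Z_K(X,x)$, defined for nondegenerate $X$, has closed graph. Indeed, let $(X_j,x_j)\to(X,x)$ and let $W_j\in\W_K(X_j)$ be invariant along the $X_j$-orbit of $x_j$. A subsequence converges in $C^1$ to a field $W$ of $C^{1,1}$ norm at most $K$, invariant along the $X$-orbit of $x$. Every singularity of $X$ is a limit of singularities of $X_j$, so $W\in\W_K(X)$.

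Hence the common continuity points of the maps $Z_K$ are residual. Let $(X,x)$ be one of them. A basis of $Z(X,x)$ lies in some $Z_K(X,x)$. For $X'$ near $X$, the set $Z_K(X',x)$ contains vectors close to this basis, and they are independent. Item (1) now follows from the Kuratowski-Ulam theorem.

For item (2), Morse functions are open and dense and have nondegenerate Hamiltonian fields. The same argument applies to $(H,x)\mapsto Z_K(X_H,x)\cap\ker d_xH$.
\end{proof}

\section{Time-reparametrizations}

A positive function $\rho\in C^\infty(M)$ defines a reparametrized field $X/\rho$ with the same orbits as $X$. We show that if small reparametrizations do not lower the dimension of $Z(X,x)$, then a cohomological equation can be solved along the orbit of $x$. The linear algebra is the maximal rank argument familiar from Flanders \cite{Fl}. The subspace $E$ below is needed only for Theorem B.

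\begin{Proposition}\label{cohomological}
Let $X$ be nondegenerate, let $Y\in\mathcal X^\infty(M)$ commute with $X$, and let $x\in M_X$. Let $E\subset T_xM$ be a subspace containing $X(x)$ and $Y(x)$. Assume that
$$\dim\big(Z(X/\rho,x)\cap E\big)\ge\dim\big(Z(X,x)\cap E\big)$$
for all $\rho$ close to $1$ in $C^\infty(M)$. Then for any $g\in C^\infty(M)$ there are a monic real polynomial $P$ and $V\in\W$ such that
$$P(Y)g=Xu, \quad \text{where } u=\langle V,X\rangle/\|X\|^2,$$
on the closure in $M_X$ of the orbit of $x$.
\end{Proposition}

Here $X$ and $Y$ act on functions as derivations.

\begin{proof}
Let $O$ be the orbit of $x$. Let $\mathcal A$ be the space of $W\in\W$ such that $W(x)\in E$ and
$$[X,W]=c_WX \quad\text{along } O$$
for some function $c_W$ on $O$. Let $\mathcal A_0$ be the space of $V\in\W$ that are parallel to $X$ along $O$. If $V=uX$ along $O$, then $V\in\mathcal A$ and $c_V=Xu$. For $W\in\mathcal A$, the derivative of $t\mapsto\Phi_{-t}W(\varphi_t(x))$ is parallel to $X(x)$. Hence $W\in\mathcal A_0$ if and only if $W(x)\in\R X(x)$. Evaluation at $x$ thus embeds $\mathcal A/\mathcal A_0$ in $E/\R X(x)$.

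For $\rho\in C^\infty(M)$ and $W\in\mathcal A$, define a function on $O$ by
$$B(\rho,W)=W\rho+\rho\,c_W.$$
This is bilinear, and for $\rho>0$ we have $[X/\rho,W]=\rho^{-2}B(\rho,W)X$ along $O$. If $V=uX$ along $O$, then $B(\rho,V)=X(\rho u)=c_{\rho V}$. Let $\mathcal Q$ be the quotient of the space of all functions on $O$ by the subspace $\{c_V:V\in\mathcal A_0\}$. Then $B$ induces linear maps
$$B_\rho:\mathcal A/\mathcal A_0\to\mathcal Q,$$
which depend linearly on $\rho$.

\bigskip
\nt{\bf Claim.} {\it If $\rho>0$, then $\ker B_\rho=\big(Z(X/\rho,x)\cap E\big)/\R X(x)$.}
\bigskip

If $W$ extends a vector of $Z(X/\rho,x)\cap E$, then $W\in\mathcal A$ and $B(\rho,W)=0$. Conversely, let $B(\rho,W)=c_V$ with $V\in\mathcal A_0$. Then $B(\rho,W-V/\rho)=0$, so $W-V/\rho$ commutes with $X/\rho$ along $O$. The Claim follows.

By the Claim and the hypothesis, $B_\rho$ has rank at most $q={\rm rank}\,B_1$ for $\rho$ near $1$. Take $W_1,\dots,W_q$ whose images under $B_1$ are independent. Since $c_Y=0$, we have $B_1Y=0$.

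Suppose that $B_fY\notin{\rm Im}\,B_1$ for some $f\in C^\infty(M)$. For $\delta\ne0$ consider the $q+1$ vectors
$$B_{1+\delta f}W_i=B_1W_i+\delta B_fW_i, \qquad \delta^{-1}B_{1+\delta f}Y=B_fY.$$
They lie in a fixed finite dimensional space and their limits as $\delta\to0$ are independent. Then $B_{1+\delta f}$ has rank greater than $q$ for small $\delta\neq0$, a contradiction.

Thus the class of $Yf=B(f,Y)$ in $\mathcal Q$ belongs to ${\rm Im}\,B_1$ for every $f$. In particular the classes of $Yg,Y^2g,\dots,Y^{q+1}g$ are dependent. This gives a monic polynomial $P$ and $V\in\mathcal A_0$ with $P(Y)g=c_V=Xu$ on $O$. Both $P(Y)g$ and $Xu$ are continuous on $M_X$, so the identity extends to the closure of $O$ in $M_X$.
\end{proof}

\section{Recurrent points}

We call $x$ {\it recurrent} for a vector field if it belongs to its own $\omega$-limit set. The goal of this section is the following proposition.

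\begin{Proposition}\label{recurrent}
Let $X$ be nondegenerate, let $Y\in\mathcal X^\infty(M)$ commute with $X$, and let $X(x)$ and $Y(x)$ be independent. Assume that $x$ is recurrent for $X_\e$ for all small rational $\e$. Let $\alpha,\alpha'\in T_x^*M$ be covectors, possibly zero, that vanish on $X(x)$ and $Y(x)$, and put $E_\e=\ker(\alpha+\e\alpha')$. Then there are $\e$ arbitrarily close to $0$ and $\rho$ arbitrarily close to $1$ in $C^\infty(M)$ such that
$$\dim\big(Z(X_\e/\rho,x)\cap E_\e\big)<\dim\big(Z(X,x)\cap E_0\big).$$
\end{Proposition}

The model is a linear flow on the $2$-torus, where one can choose $\e$ resonant. In general no $X_\e$ need have a periodic orbit, and the next lemma replaces the resonance. It is an analogue in the supremum norm of a theorem of Putnam \cite{Pu} on normal operators, and its proof is the filtered back-projection of the Radon transform.

Let $(t,s)$ be the coordinates of $\R^2$ and $(\xi_1,\xi_2)$ the dual coordinates. The Fourier transform $\hat h$ of a bounded function is taken in the sense of distributions.

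\begin{Lemma}\label{fourier}
Let $h$ be a smooth function on $\R^2$, bounded together with each of its derivatives. Let $J$ be an open interval, $K>0$, and $\mathcal C\subset C_b(\R^2)$ a compact set. Assume that, for $\e$ in a dense subset $J'$ of $J$,
$$P_\e(\partial_s)h=(\partial_t+\e\partial_s)u_\e,$$
where $u_\e\in\mathcal C$ is $C^1$ and $P_\e$ is a monic polynomial whose degree and coefficients are bounded by $K$ in absolute value. Then $\hat h$ vanishes on the open set
$$\{(\xi_1,\xi_2): |\xi_2|>K+1,\ -\xi_1/\xi_2\in J\}.$$
\end{Lemma}

\begin{proof}
Take $w\in C_c^\infty(J)$ and a Schwartz function $\kappa$ on $\R$ such that $\hat\kappa$ has compact support in $\{|\xi_2|>K+1\}$. Write $*$ for convolution in the variable $s$, and define continuous functions on $J$ by
$$G_T(\e)=\int_{-T}^T(\kappa*h)(t,\e t)\,dt.$$

\nt{\bf Claim.} {\it $\int wG_T\,d\e\to0$ as $T\to\infty$.}
\bigskip

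The roots of $P_\e$ have modulus at most $K+1$. For $\e\in J'$ we can therefore define $\kappa_\e$ by $\hat\kappa_\e(\xi_2)=\hat\kappa(\xi_2)/P_\e(i\xi_2)$, and these functions lie in a compact subset of $L^1(\R)$. Hence the functions $v_\e=\kappa_\e*u_\e$ lie in a compact subset of $C_b(\R^2)$. Since $\hat\kappa_\e$ vanishes near $0$, $\kappa_\e$ is the derivative of a Schwartz function. So each $v_\e$ is the $s$-derivative of a bounded function.

Integrate the equation along the lines of slope $\e$ and convolve with $\kappa_\e$. Since $\kappa_\e*P_\e(\partial_s)h=\kappa*h$, we get
$$G_T(\e)=v_\e(T,\e T)-v_\e(-T,-\e T) \quad\text{for } \e\in J'.$$

Given $\delta>0$, choose $v^1,\dots,v^m$ among the $v_\e$ so that every $v_\e$ is within $\delta$ of one of them. Put
$$G_T^l(\e)=v^l(T,\e T)-v^l(-T,-\e T).$$
These functions are uniformly bounded, and their integrals over any bounded interval are $O(1/T)$, because $v^l$ has a bounded primitive in $s$. Hence $\int fG_T^l\,d\e\to0$ for every $f\in L^1(J)$. The finitely many sets
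$$J_l=\{\e\in J: |G_T(\e)-G_T^l(\e)|\le2\delta \text{ for all } T>0\}$$
are closed in $J$ and cover $J'$, so they cover $J$. Split $J$ into disjoint Borel subsets of the $J_l$, and replace $G_T$ by $G_T^l$ on the $l$-th piece. This gives
$$\limsup_{T\to\infty}\Big|\int wG_T\,d\e\Big|\le2\delta\|w\|_{L^1}.$$
Since $\delta$ is arbitrary, the Claim follows.

By Fubini's theorem,
$$\int wG_T\,d\e=\int_{-T}^T\!\int_\R h(t,s)\,\theta(t,s)\,ds\,dt, \qquad \theta(t,s)=\int w(\e)\kappa(\e t-s)\,d\e.$$
Fourier inversion for $\kappa$ and the substitution $\xi_1=-\e\xi_2$ give
$$\theta(t,s)=\iint\chi(\xi)\,e^{-i(\xi_1t+\xi_2s)}\,d\xi, \qquad \chi(\xi)=\frac{w(-\xi_1/\xi_2)\,\hat\kappa(\xi_2)}{2\pi|\xi_2|}.$$
Here $\chi\in C_c^\infty(\R^2)$, so $\theta$ is integrable and the Claim says that $\langle\hat h,\chi\rangle=0$. Every translate of $h$ satisfies the hypotheses with the same $J$ and $K$. Hence $\chi\hat h=0$. For any point of the open set in the statement, $w$ and $\kappa$ can be chosen so that $\chi\ne0$ at that point. Lemma \ref{fourier} is proved.
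\end{proof}

From now on $X$, $Y$, $x$ and $E_\e$ are as in Proposition \ref{recurrent}. Let $I\subset[-\e_0,\e_0]$ be an open interval around $0$ such that $x$ is recurrent for $X_\e$ for all rational $\e\in I$. Let $\eta_s$ be the flow of $Y$. We have an action of $\R^2$ given by
$$\Gamma_p=\varphi_t\circ\eta_s, \qquad p=(t,s),$$
and the flow of $X_\e$ is $\Gamma_{(t,\e t)}$. Let $S$ be the closure of $\{\Gamma_px:p\in\R^2\}$ in $M$.

\begin{Lemma}\label{spectrum}
There are $g\in C^\infty(M)$ and $R>0$ such that, for $h(p)=g(\Gamma_px)$, the support of $\hat h$ meets every disc of radius $R+1$.
\end{Lemma}

\begin{proof}
Since $X(x)$ and $Y(x)$ are independent, $p\mapsto\Gamma_px$ embeds a closed disc $\Delta$ centered at $0$. Take a Schwartz function $\phi$ on $\R^2$ with $\int\phi=1$ and with $\hat\phi$ supported in the unit disc. Choose $R$ so large that $\phi_R(p)=R^2\phi(Rp)$ satisfies $\int_{\R^2\setminus\Delta}|\phi_R|<1/2$. For $\xi\in\mathbb Z^2$ put
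$$\ell_\xi(g)=\int g(\Gamma_px)\,e^{-i\xi\cdot p}\phi_R(p)\,dp.$$

There is a smooth complex function $g$ with $|g|\le1$ and $g(\Gamma_px)=e^{i\xi\cdot p}$ for $p\in\Delta$. It satisfies $|\ell_\xi(g)-1|<1$. So $\ker\ell_\xi$ is a proper closed subspace of the real space $C^\infty(M)$. By Baire's theorem there is a real $g$ with $\ell_\xi(g)\ne0$ for all $\xi\in\mathbb Z^2$. For this $g$, the support of $\hat h$ meets the closed disc of radius $R$ around every point of $\mathbb Z^2$.
\end{proof}

\begin{Lemma}\label{transitive}
There is a residual set $I_1\subset I$ such that, for $\e\in I_1$, the $\omega$-limit set of $x$ under $X_\e$ is $S$.
\end{Lemma}

\begin{proof}
Fix $\sigma\in\mathbb Q$ and $j\in\mathbb N$. The set of $\e\in I$ such that $d(\Gamma_{(t,\e t)}x,\eta_\sigma x)<1/j$ for some $t>j$ is open. It is also dense. Indeed, for rational $\e$ there are $t_i\to\infty$ with $\Gamma_{(t_i,\e t_i)}x\to x$. Then $\e_i=\e+\sigma/t_i$ tends to $\e$, and $\Gamma_{(t_i,\e_it_i)}x\to\eta_\sigma x$.

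Let $I_1$ be the intersection of these sets. For $\e\in I_1$ the $\omega$-limit set contains $\eta_\sigma x$ for all $\sigma$. It is closed, $X_\e$-invariant and contained in $S$, so it equals $S$.
\end{proof}

The next lemma says that passing from $X$ to a typical $X_\e$ does not raise the dimension.

\begin{Lemma}\label{dimension}
There is a residual set $I_2\subset I_1$ such that, for $\e\in I_2$,
$$\dim\big(Z(X_\e,x)\cap E_\e\big)\le\dim\big(Z(X,x)\cap E_0\big).$$
\end{Lemma}

\begin{proof}
Let $\W|_S$ be the space of restrictions to $S$ of the elements of $\W$. The group $\R^2$ acts on it by $(\Gamma_p^*W)(y)=(d\Gamma_p)^{-1}W(\Gamma_py)$. Let $\mathcal V_\e\subset\W|_S$ be the subspace fixed by the flow of $X_\e$.

For $\e\in I_1$ the $X_\e$-orbit of $x$ is dense in $S$, so evaluation at $x$ is an isomorphism from $\mathcal V_\e$ onto $Z(X_\e,x)$. The action preserves $\mathcal V_\e$ and is continuous on it. Hence
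$$\Gamma_{(t,s)}^*=\exp\big((s-\e t)A_\e\big) \quad\text{on } \mathcal V_\e$$
for some linear map $A_\e$ of $\mathcal V_\e$.

\bigskip
\nt{\bf Claim 1.} {\it For a residual set of $\e\in I_1$, the map $A_\e$ is nilpotent.}
\bigskip

Call a nonzero continuous complex vector field $W$ along $S$ an {\it eigenfield} if $\Gamma_p^*W=e^{\lambda(p)}W$ for some real-linear $\lambda:\R^2\to\mathbb C$. Then $W(x)\ne0$. Choose eigenfields $W_1,\dots,W_q$, with exponents $\lambda_1,\dots,\lambda_q$, whose values at $x$ are a basis of the span of the values at $x$ of all eigenfields. If $W$ is an eigenfield with $W(x)=\sum c_iW_i(x)$, then
$$W(\Gamma_px)=\sum c_i\,e^{\lambda(p)-\lambda_i(p)}\,W_i(\Gamma_px).$$
The $W_i$ are independent near $x$, and some $c_i$ is nonzero. For this $i$, continuity gives
\begin{equation}\label{character}
e^{\lambda(p)-\lambda_i(p)}\to1 \quad\text{as } \Gamma_px\to x.
\end{equation}

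Suppose that $A_\e$ has an eigenvalue $\mu_\e\ne0$ for a nonmeager set of $\e$. Then (\ref{character}) applies to $\lambda(t,s)=\mu_\e(s-\e t)$. Splitting this set into countably many parts, we find an index $i$, numbers $\sigma\in\mathbb Q$ and $\delta,r\in(0,1)$, and a dense subset $J'$ of an open interval $J\subset I$ such that, for all $\e\in J'$,
$$|\mu_\e|\le1/\delta, \qquad |e^{\mu_\e\sigma}-1|\ge\delta,$$
$$\big|e^{\mu_\e(s-\e t)-\lambda_i(p)}-1\big|\le\delta/10 \quad\text{whenever } d(\Gamma_px,x)<r.$$

By recurrence for a rational slope in $J$, there is $p=(t,s)$ with $d(\Gamma_px,x)<r$ such that both $s/t$ and $(s-\sigma)/t$ lie in $J$. Fix this $p$ and put $z=e^{-\lambda_i(p)}$. Letting $\e\to s/t$ in $J'$ gives $|z-1|\le\delta/10$. Letting $\e\to(s-\sigma)/t$ in $J'$ gives a number $\zeta$ with $|\zeta-1|\ge\delta$ and $|\zeta z-1|\le\delta/10$. Then $\frac9{10}\delta\le|z||\zeta-1|\le\frac15\delta$, which is absurd. Claim 1 follows.

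Put $\mathcal N_0=\{0\}$. Inductively, let $\mathcal N_j$ be the space of $W\in\W|_S$ such that $p\mapsto\Gamma_p^*W-W$ is a polynomial map into $\mathcal N_{j-1}$. These are increasing invariant subspaces. Let $\mathcal N$ be their union. If $A_\e$ is nilpotent then $\mathcal V_\e\subset\mathcal N$, since $\ker A_\e^j\subset\mathcal N_j$.

\bigskip
\nt{\bf Claim 2.} {\it Evaluation at $x$ is injective on $\mathcal N$.}
\bigskip

Assume it is injective on $\mathcal N_{j-1}$. Then $\mathcal N_{j-1}$ is finite dimensional, and evaluation at points of $S$ near $x$ is uniformly bounded below on it. Let $W\in\mathcal N_j$ with $W(x)=0$, and put
$$Q(p)=W-\Gamma_{-p}^*W\in\mathcal N_{j-1}.$$
The field $\Gamma_{-p}^*W$ vanishes at $\Gamma_px$, so the value of $Q(p)$ at $\Gamma_px$ is $W(\Gamma_px)$. Hence $Q(p)\to0$ as $\Gamma_px\to x$.

For rational $\e\in I$, the polynomial $t\mapsto Q(t,\e t)$ thus tends to $0$ along a sequence $t_i\to\infty$, and so it is zero. A polynomial vanishing on infinitely many lines is zero. Therefore $W$ is invariant under the action, and $W(x)=0$ gives $W=0$. Claim 2 follows by induction.

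So $\mathcal N$ is finite dimensional and the action on it is continuous. Write it as $\Gamma^*_{(t,s)}=\exp(tD_1+sD_2)$, and define
$$L_\e:\mathcal N\to\mathcal N\times\R, \qquad L_\e W=\big((D_1+\e D_2)W,\ (\alpha+\e\alpha')(W(x))\big).$$
For $\e$ as in Claim 1, evaluation at $x$ identifies $\ker L_\e$ with $Z(X_\e,x)\cap E_\e$. It also embeds $\ker L_0$ in $Z(X,x)\cap E_0$. The minors of $L_\e$ are polynomials in $\e$, so $\dim\ker L_\e\le\dim\ker L_0$ for all but finitely many $\e$. Lemma \ref{dimension} is proved.
\end{proof}

\nt{\bf Proof of Proposition \ref{recurrent}}. ~
Suppose the conclusion fails. After shrinking $I$, we have
$$\dim\big(Z(X_\e/\rho,x)\cap E_\e\big)\ge\dim\big(Z(X,x)\cap E_0\big)$$
for all $\e\in I$ and all $\rho$ near $1$. By Lemma \ref{dimension}, the field $X_\e$ and the subspace $E_\e$ then satisfy the hypothesis of Proposition \ref{cohomological} for every $\e\in I_2$.

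Let $g$ and $h$ be given by Lemma \ref{spectrum}. By Proposition \ref{cohomological} and Lemma \ref{transitive}, for $\e\in I_2$ there are a monic polynomial $P_\e$ and $V_\e\in\W$ with
$$P_\e(Y)g=X_\e u_{V_\e,\e} \quad\text{on } S\cap M_X.$$
By Baire's theorem there is $K$ such that, for a dense set of $\e$ in some open interval $J$, we have $V_\e\in\W_K$ and the degree and coefficients of $P_\e$ are bounded by $K$. Put $u_\e(p)=u_{V_\e,\e}(\Gamma_px)$. Then
$$P_\e(\partial_s)h=(\partial_t+\e\partial_s)u_\e,$$
and by Lemma \ref{compact} these $u_\e$ lie in a compact subset of $C_b(\R^2)$. By Lemma \ref{fourier}, $\hat h$ vanishes on an open set that contains arbitrarily large discs. This contradicts Lemma \ref{spectrum}. \qed

\section{Wandering points}

Put $n=d-1$ and $k=4d^2$. Near a wandering point a time-reparametrization alone destroys the symmetries transverse to the flow.

\begin{Proposition}\label{wandering}
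Let $X$ be nondegenerate and let $U$ be an open set containing a wandering point of $X$. Then there are $y\in U$ and $\rho$ arbitrarily close to $1$ in $C^\infty(M)$ such that every $C^k$ vector field on $M$ that commutes with $X/\rho$ is parallel to $X$ at $y$.
\end{Proposition}

Take a small open disc $D\subset U$ through the wandering point, transverse to $X$, such that $(y,t)\mapsto\varphi_t(y)$ embeds $D\times\R$ in $M$. Identify $D$ with an open subset of $\R^n$. In these coordinates $X=\partial_t$, and a field commuting with $X$ has the form $(a(y),\tau(y))$, with $a(y)\in\R^n$ and $\tau(y)\in\R$.

Let $\mathcal G^+$ be the linear space of pairs $(a,\tau)$ such that some $C^k$ vector field on $M$ equals $(a(y),\tau(y))$ on $D\times[1,\infty)$. Define $\mathcal G^-$ in the same way with $D\times(-\infty,0]$. We show that these two spaces have few jets.

\begin{Lemma}\label{second}
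Let $\mathcal G$ be $\mathcal G^+$ or $\mathcal G^-$. For almost every $y\in D$ there is a nonzero $e\in\R^n$ such that, for any $(a,\tau)\in\mathcal G$ with zero $1$-jet at $y$:

$(1)$ $\partial_e^2a(y)=0$;

$(2)$ if the $2$-jet of $a$ at $y$ is zero, then $\partial_e^2\tau(y)=0$.
\end{Lemma}

\begin{proof}
We treat $\mathcal G^+$, the other case being symmetric. Let $N_y$ be the orthogonal complement of $X(y)$. Let $\psi_t:N_y\to N_{\varphi_t(y)}$ be the linear Poincar\'e flow, that is, $\Phi_t$ followed by the orthogonal projection. We identify $T_yD$ with $N_y$ by projection, and write $m(\psi_t)$ for the minimum of $\|\psi_te\|$ over unit vectors $e\in N_y$.

Up to a positive factor depending only on $y$, the Jacobian of $(y,t)\mapsto\varphi_t(y)$ is $\|X(\varphi_t(y))\|\,|\det\psi_t|$. Apply (\ref{volume}) with $\beta=1+n/2<d$. For almost every $y$ we get
$$\int_\R\frac{|\det\psi_t|}{\|X(\varphi_t(y))\|^{n/2}}\,dt<\infty.$$
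Since $m(\psi_t)^n\le|\det\psi_t|$, there are $t_j\to+\infty$ with
\begin{equation}\label{contract}
\frac{m(\psi_{t_j})^2}{\|X(\varphi_{t_j}(y))\|}\to0.
\end{equation}
In particular $m(\psi_{t_j})\to0$. Take unit vectors $e_j$ with $\|\psi_{t_j}e_j\|=m(\psi_{t_j})$. We may assume $e_j\to e$.

Let $(a,\tau)$ have zero $1$-jet at $y$, and let $W$ be a corresponding field on $M$. Then $W$ has zero $1$-jet at $\varphi_t(y)$ for $t>1$. Its second derivative there is a tensor, independent of coordinates, whose norm is bounded by a constant $K$. This tensor vanishes when one of its arguments is $X$. Evaluating it on $\Phi_{t_j}e_j$, we get
$$\big\|\Phi_{t_j}\big(\partial_{e_j}^2a(y)\big)+\partial_{e_j}^2\tau(y)\,X(\varphi_{t_j}(y))\big\|\le K\,m(\psi_{t_j})^2.$$
Projecting to the normal space gives $\|\partial_{e_j}^2a(y)\|\le K\,m(\psi_{t_j})\to0$, which is (1). If the $2$-jet of $a$ is zero, then the first term vanishes and (\ref{contract}) gives (2).
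\end{proof}

Let $\nu=\binom{k+n-1}{n-1}$ be the dimension of the space of $k$-jets of functions of $n-1$ variables. The next lemma is the classical prolongation of a linear differential system.

\begin{Lemma}\label{jets}
There is $y\in D$ such that, for both $\mathcal G=\mathcal G^+$ and $\mathcal G=\mathcal G^-$, the $k$-jets at $y$ of the elements of $\mathcal G$ form a space of dimension at most $2d\nu$.
\end{Lemma}

\begin{proof}
The dimension of $\{j^2W(y):W\in\mathcal G\}$ is a bounded lower semicontinuous function of $y$, so it is locally constant on an open dense set. Choose $y$ where this holds and where Lemma \ref{second} applies, for both $\mathcal G^+$ and $\mathcal G^-$. Fix one of them, and take linear coordinates with $\partial_e=\partial_1$.

Take $W_1,\dots,W_q\in\mathcal G$ whose $2$-jets are a basis at every point near $y$. For any $W=(a,\tau)\in\mathcal G$ we then have $j^2W=\sum c_i\,j^2W_i$ near $y$, with $C^{k-2}$ functions $c_i$.

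Assume that $\partial^\gamma W(y)=0$ for all multi-indices $\gamma$ with $|\gamma|\le k$ and $\gamma_1\le1$. These are at most $2d\nu$ linear conditions, so it is enough to show that they imply $j^kW(y)=0$. They clearly imply $j^1W(y)=0$.

Suppose $j^{l-1}W(y)=0$, where $2\le l\le k$. The derivatives of $j^2W$ of order less than $l-2$ vanish at $y$, hence so do those of the $c_i$. For $|\gamma|=l-2$ we get
$$j^2(\partial^\gamma W)(y)=\sum\partial^\gamma c_i(y)\,j^2W_i(y).$$
This is the $2$-jet of an element of $\mathcal G$ with zero $1$-jet at $y$. By item (1) of Lemma \ref{second}, $\partial_1^2\partial^\gamma a(y)=0$ for all such $\gamma$. Together with our assumption this gives $j^la(y)=0$. Then item (2) gives $\partial_1^2\partial^\gamma\tau(y)=0$, so $j^lW(y)=0$. The lemma follows by induction on $l$.
\end{proof}

\nt{\bf Proof of Proposition \ref{wandering}}. ~
Let $y$ be given by Lemma \ref{jets}. Fix $b\in C_c^\infty((0,1))$ with $\int b=1$. For a small $\Theta\in C_c^\infty(D)$, put $\rho=1+b(t)\Theta$ on $D\times\R$ and $\rho=1$ elsewhere. Then $X/\rho=\partial_{t'}$ in the coordinate $t'=\int_0^t\rho$. We have $t'=t$ for $t\le0$ and $t'=t+\Theta$ for $t\ge1$.

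A $C^k$ field on $M$ that commutes with $X/\rho$ has components independent of $t'$. In the old coordinates it therefore gives pairs $(a,\tau^-)\in\mathcal G^-$ and $(a,\tau^+)\in\mathcal G^+$ with
$$a\cdot\nabla\Theta=\tau^--\tau^+.$$

Suppose $a(y)\ne0$. Once the $k$-jets of the two pairs are given, this equation determines $j^k\Theta(y)$ from its restriction to a hyperplane transverse to $a(y)$. That leaves at most $\nu$ parameters. By Lemma \ref{jets}, $j^k\Theta(y)$ thus belongs to a fixed semialgebraic set of dimension at most $(4d+1)\nu$. But the space of all $k$-jets of functions on $D$ at $y$ has dimension
$$\binom{k+n}{n}=\Big(\frac kn+1\Big)\nu>(4d+1)\nu.$$
So there are arbitrarily small jets outside that set. Let $\Theta$ be the polynomial with such a jet, multiplied by a fixed cutoff function equal to $1$ near $y$. Then $a(y)=0$ for every $C^k$ field commuting with $X/\rho$, as required. \qed

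\section{Proof of Theorem A}

For $K\in\mathbb N$ and $X\in\mathcal X^\infty(M)$, let $\mathcal Z_K(X)$ be the set of vector fields of $C^{k,1}$ norm at most $K$ that commute with $X$, with the $C^k$ topology. Let $\mathcal I_K(X)$ be the set of functions on $M$ that are constant along the orbits of $X$, bounded by $K$ and $K$-Lipschitz, with the uniform topology. Both maps have closed graph and take values in the nonempty compact subsets of a compact metric space. By Fort's theorem their common continuity points, for all $K$, form a residual set $\mathcal R_2$.

\bigskip
\nt{\bf Proof of Theorem A}. ~
Let $\mathcal R=\mathcal R_1\cap\mathcal R_2$, where $\mathcal R_1$ is given by Proposition \ref{generic}. Let $X\in\mathcal R$ and let $Y\in\mathcal X^\infty(M)$ commute with $X$.

\bigskip
\nt{\bf Claim.} {\it $X$ and $Y$ are linearly dependent at every point.}
\bigskip

Suppose they are independent on the closure of an open ball $U$. We have $Y\in\mathcal Z_K(X)$ for some $K$. By the continuity of $\mathcal Z_K$ at $X$, every $X'$ in an open neighborhood $\mathcal U$ of $X$ commutes with a $C^k$ field that is independent of $X'$ at every point of $U$.

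For small $\e$, the field $X_\e$ is nondegenerate and belongs to $\mathcal U$. By Proposition \ref{wandering} it has no wandering point in $U$. Hence, for every $j$, the points of $U$ that return within distance less than $1/j$ at some time greater than $j$ form an open dense subset of $U$. So the recurrent points of $X_\e$ are residual in $U$.

Choose $x\in U$ that is recurrent for $X_\e$ for all small rational $\e$ and belongs to the residual set of item (1) of Proposition \ref{generic}. Apply Proposition \ref{recurrent} with $\alpha=\alpha'=0$. It gives fields $X'$ arbitrarily close to $X$ with $\dim Z(X',x)<\dim Z(X,x)$. This contradicts the choice of $x$, and the Claim follows.

Thus $Y=fX$ on $M_X$, where $f$ is smooth and $Xf=0$. We check that $f$ extends smoothly to $M$. Near a singularity, trivialize $TM$ and use the components $z_1,\dots,z_d$ of $X$ as coordinates. The components of $Y$ satisfy $z_2Y_1=z_1Y_2$, so $Y_1$ vanishes on $\{z_1=0\}$. Hence $Y_1/z_1$ is smooth, and it extends $f$.

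It remains to exclude nonconstant smooth first integrals. This is a known use of Sard's theorem (see Hurley \cite{Hu} and \cite{LOS}), and we include the argument. If $f$ is not constant, its range contains an interval $[c_1,c_2]$ of regular values, with $c_1<c_2$. For any $\delta>0$, the derivative of $f$ along $X+\delta\nabla f$ is $\delta\|\nabla f\|^2$. So this field has an orbit going from $\{f=c_1\}$ to $\{f=c_2\}$. But $f\in\mathcal I_K(X)$ for some $K$, and $\mathcal I_K$ is continuous at $X$. For small $\delta$, the field $X+\delta\nabla f$ therefore has a first integral uniformly within $(c_2-c_1)/3$ of $f$, which cannot be constant on that orbit. This contradiction shows that $f$ is constant, and Theorem A is proved. \qed

\section{Proof of Theorem B}

A Hamiltonian flow on a closed manifold has no wandering points, so only Proposition \ref{recurrent} is needed. The one new point is that a time-reparametrization can be realized by a Hamiltonian on a single energy level.

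\bigskip
\nt{\bf Proof of Theorem B}. ~
Let $\mathcal H$ be given by item (2) of Proposition \ref{generic}. Let $H\in\mathcal H$ and $\{F,H\}=0$, and suppose that $dF\wedge dH\ne0$ on a nonempty open set $U$. The fields $X=X_H$ and $Y=X_F$ commute and are independent on $U$. The field $X_\e$ is the Hamiltonian field of $H_\e=H+\e F$. It preserves volume, so its recurrent points are residual.

Choose $x\in U$ that is recurrent for $X_\e$ for all rational $\e$ and belongs to the residual set of item (2) of Proposition \ref{generic}. The covectors $\alpha=d_xH$ and $\alpha'=d_xF$ vanish on $X(x)$ and $Y(x)$, and $E_\e=\ker d_xH_\e$. Take $\e$ and $\rho$ from Proposition \ref{recurrent}, and put
$$H'=c+\frac{H_\e-c}{\rho}, \qquad c=H_\e(x).$$
Then $H'$ is as close to $H$ in $C^\infty(M)$ as we wish.

On the level $\Sigma=\{H_\e=c\}$ we have $dH'=dH_\e/\rho$, so $X_{H'}=X_\e/\rho$ on $\Sigma$. Hence the two fields have the same flow and the same singularities on $\Sigma$, which contains the closure of the orbit of $x$. Near this orbit $\Sigma$ is a smooth hypersurface, so their tangent flows agree on $T_x\Sigma=E_\e=\ker d_xH'$. Therefore
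$$Z(X_{H'},x)\cap\ker d_xH'=Z(X_\e/\rho,x)\cap E_\e.$$
By Proposition \ref{recurrent}, this space has smaller dimension than $Z(X_H,x)\cap\ker d_xH$. This contradicts the choice of $x$, and Theorem B is proved. \qed

\end{document}
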